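\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\title{Continuous and smooth valuations on manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\eps{\varepsilon}
\def\ck{\mathcal{K}}
\def\cq{\mathcal{Q}}
\def\cp{\mathcal{P}}
\def\ct{\mathcal{T}}
\def\cc{\mathcal{C}}
\def\ce{\mathcal{E}}
\def\conv{\operatorname{conv}}
\def\aff{\operatorname{aff}}
\def\qed{ Q.E.D.}
\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
We prove that a continuous valuation on a manifold is given by integration of smooth forms over the normal cycle as soon as its value on a simplex depends smoothly on the vertices. In a linear space this removes quasi-smoothness from Alesker's theory and shows that polynomial valuations are dense among all continuous valuations on convex bodies.

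We also prove Alesker's conjecture that continuous valuations form a sheaf, attach to each of them a current which is smooth exactly when the valuation is, and deduce a Hadwiger type theorem for all isotropic spaces.
\end{abstract}

\tableofcontents

\section{Introduction.}\setcounter{subsection}{1}

Let $X$ be a smooth manifold of dimension $n$. We assume throughout that $n\geq 2$, the case of curves being elementary. Let $\cp(X)$ be the family of compact submanifolds with corners of $X$. In \cite{A2} Alesker introduced two classes of finitely additive measures on $\cp(X)$. The \emph{continuous} valuations are those which respect the convergence of characteristic cycles of bounded mass. The \emph{smooth} valuations are defined by further conditions in charts, and he proved that they are exactly the functionals
\begin{equation}\label{forms}
P\mapsto \nu(P)+\int_{N(P)}\omega ,
\end{equation}
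where $\nu$ is a smooth density, $N(P)\subset\PP_+(T^*X)$ is the normal cycle, and $\omega$ is a smooth $(n-1)$-form twisted by the orientation bundle.

Chief among these further conditions is \emph{quasi-smoothness}: the function $(t,x)\mapsto\phi(tK+x)$ has to be of class $C^n$ up to $t=0$, continuously in the convex body $K$. In addition $\phi$ has to be a smooth vector of the affine group in the space of quasi-smooth valuations. The introduction of \cite{A2} leaves open how much of this is needed. Our first result is that a much weaker condition suffices. By a \emph{chart} we always mean a diffeomorphism of an open subset of $X$ onto $\RR^n$.

\begin{theorem}\label{thm-manifold}
For a finitely additive measure $\mu$ on $\cp(X)$ the following are equivalent.

(i) $\mu$ is a smooth valuation, i.e.\ has the form (\ref{forms}).

(ii) $\mu$ is a continuous valuation, and $a\mapsto\mu(f_a(P))$ is infinitely differentiable for every $P\in\cp(X)$ and every smooth finite dimensional family $f_a$ of diffeomorphisms of $X$.

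(iii) In every chart $\mu$ is continuous on convex sets in the Hausdorff metric, and $X$ is covered by charts in which the value of $\mu$ on a non-degenerate $n$-simplex is a smooth function of the vertices.
\end{theorem}

The main work is done in a linear space $V=\RR^n$. Let $CV(V)$ be the Fr\'echet space of all continuous valuations on convex compact subsets of $V$, and let $SV(V)$ be the space of smooth valuations of \cite{A1,A2}.

\begin{theorem}\label{thm-linear}
Fix an $n$-simplex $\Delta\subset V$. For $\phi\in CV(V)$ the following are equivalent.

(i) $\phi(K)=\int_{N(K)}\omega$ for some smooth $(n-1)$-form $\omega$ on $V\times S^{n-1}$.

(ii) The function $g\mapsto\phi(g\Delta)$ on the affine group is smooth.

(iii) $\phi$ is a smooth vector in $CV(V)$ for the group of rigid motions.
\end{theorem}

\begin{corollary}\label{cor-dense}
$SV(V)$ is the space of all smooth vectors of the affine group in $CV(V)$. Smooth polynomial valuations are dense in $CV(V)$.
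\end{corollary}

Here $\phi$ is polynomial if $x\mapsto\phi(K+x)$ is a polynomial of degree bounded independently of $K$. The density statement extends to arbitrary continuous valuations the density of smooth valuations among translation invariant ones. Even approximation by quasi-smooth valuations was an open problem, see the introduction of \cite{K1}.

The next result is Conjecture 2.4.5 of \cite{A2}.

\begin{theorem}\label{thm-sheaf}
Continuous valuations form a sheaf on $X$.
\end{theorem}

Continuous valuations need not be given by forms, not even by continuous ones (Example \ref{example}). The description (\ref{forms}) extends to them in another way. Bernig and Br\"ocker \cite{BB} attached to a smooth valuation $\mu$ an $n$-form $T_\mu$ on $\PP_+(T^*X)$, recalled in Subsection \ref{bg-man}. Let us say that smooth valuations $\mu_j$ converge \emph{boundedly} to $\mu$ if they converge pointwise on $\cp(X)$ and, in every chart, are uniformly bounded on the convex polytopes lying in any given ball.

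\begin{theorem}\label{thm-current}
Let $\mu$ be a continuous valuation on $X$.

(i) There are smooth valuations $\mu_j$ converging boundedly to $\mu$.

(ii) For any such sequence the forms $T_{\mu_j}$ converge to a current $T_\mu$ depending only on $\mu$. The map $\mu\mapsto T_\mu$ commutes with diffeomorphisms.

(iii) $\mu$ is determined by $T_\mu$ and by its values on points. It is smooth if and only if $T_\mu$ is smooth.
\end{theorem}

\begin{corollary}\label{cor-hadwiger}
Let a Lie group $H$ act on $X$, transitively on $\PP_+(T^*X)$. Then every $H$-invariant continuous valuation is smooth, and such valuations form a finite dimensional space.
\end{corollary}

For example, on the complex projective and hyperbolic spaces of complex dimension $m$ the invariant continuous valuations are precisely the smooth ones studied in \cite{BFS}, which form a space of dimension $\binom{m+2}{2}$.

Let us compare these results with earlier work. The representation of $SV(V)$ by forms was obtained in \cite{A1} from the Irreducibility Theorem \cite{A4} and the Casselman--Wallach theorem. For translation invariant $GL(V)$-smooth valuations Hofst\"atter and Knoerr \cite{HK} found a proof avoiding these tools. Our proof of Theorem \ref{thm-linear} uses neither of them, and it does not reduce to the translation invariant case.

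The closest work is that of Knoerr \cite{K1,K2}. He showed that if a valuation on polytopes is smooth along the orbits of the affine group, then $\phi(tP+x)$ is smooth up to $t=0$ for each fixed polytope $P$. He used this to prove Hadwiger's theorem for polytopes on the sphere and in hyperbolic space; for the sphere see also \cite{WW,L}. His method gives no uniformity in $P$ and no representation by forms. Such a representation really needs continuity beyond polytopes: by Wannerer \cite{W} there are valuations on polytopes which are smooth on simplices and have no continuous extension to convex bodies. The theorems of \cite{K1,K2,WW,L} assume continuity on fewer sets than Corollary \ref{cor-hadwiger} does, so they are not special cases of it.

The idea of the proof is to treat a valuation as a non-linear functional of the support function, and to show that its first variation is an operator of Monge--Amp\`ere type. Several ingredients come from elsewhere. The use of the canonical simplex decomposition to gain differentiability is close to \cite[Theorem 3.1]{K1}. Our higher variations are non-linear analogues of the Goodey--Weil distributions \cite{GW}, whose locality was found in \cite{A3}. The algebra in Proposition \ref{prop-MA} is familiar from the calculus of variations \cite{AD,BCO}. On manifolds we use de Rham's scheme of regularization, and generic slicing of normal cycles in the spirit of \cite{Fu}.

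The plan is as follows. Section \ref{background} collects known facts. Section \ref{linear} deals with linear spaces and proves Theorem \ref{thm-linear} and Corollary \ref{cor-dense}. The remaining results are proved in Section \ref{manifolds}.

\section{Background.}\label{background}

Nothing in this section is new.

\subsection{Convex sets.}\label{bg-convex}

Let $V=\RR^n$, let $S$ be its unit sphere, and let $B_R$ be the closed ball of radius $R$ about $0$. Denote by $\ck$ the space of non-empty convex compact sets with the Hausdorff metric. Let $\cq\subset\ck$ be the set of polytopes, and $\ck^+\subset\ck$ the set of bodies with smooth boundary of positive curvature.

Functions on $S$ are extended to $V\setminus\{0\}$ by homogeneity of degree one. For $f\in C^\infty(S)$ and $u\in S$ put
$$J_uf=\big(\nabla f(u),\nabla^2f(u)|_{u^\perp}\big)\in V\times Sym(u^\perp).$$
This pair is equivalent to the 2-jet of $f$ at $u$. We identify a body $K$ with its support function $h_K$. Then $\ck^+$ is the $C^2$-open convex cone of those real $h\in C^\infty(S)$ for which $\nabla^2h(u)|_{u^\perp}>0$ for all $u$. The normal cycle $N(h)\subset V\times S$ is parametrized by $u\mapsto(\nabla h(u),u)$.

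We use the following facts; see \cite{Sch} for the first two and \cite{AF} for the third.

(a) A valuation $\phi$ on $\cq$ extends to a linear functional on the span of the indicator functions of polytopes. For $P\in\cq$ and a linear map $\ell$ into $V$, the function $L\mapsto\phi(P+\ell L)$ is again a valuation.

(b) If $\min(h_K,h_L)$ is convex, then $K\cup L$ is convex, and the support functions of $K\cap L$ and $K\cup L$ are $\min(h_K,h_L)$ and $\max(h_K,h_L)$.

(c) The mass of $N(K)$ is bounded for $K\subset B_R$. The normal and the characteristic cycle depend continuously, as currents, on $K\in\ck$.

\subsection{Valuations on manifolds.}\label{bg-man}

References to \cite{A2} follow the numbering of its arXiv version. Members of $\cp(X)$ are allowed to be disconnected or empty, as is needed in order to intersect them transversally. Each of them admits a smooth triangulation \cite[Proposition 2.1.8]{A2}.

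A function $\mu\colon\cp(X)\to\CC$ is a \emph{finitely additive measure} if the following holds for each subdivision of each $P$ into members of $\cp(X)$: the values of $\mu$ on the cells and on $P$ are values of one additive function on the lattice of unions of cells. Such measures form a sheaf \cite[Proposition 2.3.2]{A2}.

The characteristic cycle $CC(P)\subset T^*X$ is the union of the cones dual to the tangent cones of $P$. We write $P_j\to P$ if all $P_j$ lie in a compact set, the volumes of $N(P_j)$ are bounded, and $CC(P_j)\to CC(P)$ as currents. A finitely additive measure is a \emph{continuous valuation} if $P_j\to P$ implies $\mu(P_j)\to\mu(P)$. These valuations form a space $\cc(X)$. Note that if $P_j\to P$ and diffeomorphisms $f_j$ tend to $f$ in the $C^\infty$-topology, then $f_j(P_j)\to f(P)$.

A measure is a \emph{smooth valuation} if it has the form (\ref{forms}) near every point. This agrees with the original definition, and $\nu,\omega$ can then be chosen globally \cite[Lemma 2.4.8, Corollary 3.1.10]{A2}.

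For a smooth valuation $\mu$ put $T_\mu=D\omega+p^*\nu$. Here $p\colon\PP_+(T^*X)\to X$ is the projection, and $D$ is the Rumin operator: $D\omega=d(\omega+\omega')$, where $\omega'$ is the unique multiple of a contact form $\alpha$ for which $D\omega$ is also a multiple of $\alpha$. By \cite{BB} the closed form $T_\mu$ depends only on $\mu$. The construction commutes with diffeomorphisms.

\section{Valuations on a linear space.}\label{linear}

In Subsection \ref{tame} we introduce a class of valuations which serves both $CV(V)$ and $\cc(X)$. In Subsection \ref{diff} we differentiate with respect to the support function, and in Subsection \ref{variation} we compute the first variation. Subsection \ref{apriori} contains an a priori estimate and the proofs of the main results.

\subsection{Tame and regular valuations.}\label{tame}

\begin{definition}
A function $\phi\colon\cq\cup\ck^+\to\CC$ is a \emph{tame valuation} if it is a valuation on $\cq$ and is continuous at each element of $\ck^+$ and at each simplex of any dimension.
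\end{definition}

Elements of $CV(V)$ restrict to tame valuations.

\begin{lemma}\label{lem-tame}
Let $\phi$ be tame.

(i) $\phi$ is bounded on the sets contained in any ball.

(ii) For each $K\in\cq\cup\ck^+$ the function $g\mapsto\phi(gK)$ on the affine group is continuous.

(iii) If $\phi$ vanishes on $\ck^+$, then $\phi=0$.

(iv) If $h_1,h_2,\min(h_1,h_2),\max(h_1,h_2)\in\ck^+$, then
$$\phi(\min(h_1,h_2))+\phi(\max(h_1,h_2))=\phi(h_1)+\phi(h_2).$$
\end{lemma}

{\bf Proof.} By continuity at points, $\phi$ is bounded on the polytopes lying in a small neighborhood of any point. Cutting by a fixed fine cubical grid and using inclusion-exclusion gives (i) for polytopes. Continuity then gives it for $\ck^+$. Parts (ii) and (iii) follow by triangulating polytopes.

For (iv) let $K_1,K_2$ be the two bodies, and take finite $\eps$-nets $A_i\subset K_i$. Since $K_1\cup K_2$ is convex, each segment $[a_1,a_2]$ with $a_i\in A_i$ meets $K_1\cap K_2$. Take a finite $\eps$-net $A\subset K_1\cap K_2$ meeting all these segments, and put $P_i=\conv(A_i\cup A)$. Then $\min(h_{P_1},h_{P_2})=h_{\conv A}$. So $P_1\cup P_2$ is convex and $P_1\cap P_2=\conv A$. Apply the valuation property to $P_1,P_2$ and let $\eps\to0$. \qed

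Let $G$ be the group of orientation preserving rigid motions and $\mathfrak g$ its Lie algebra. For $Y\in\mathfrak g$ put $(Y\phi)(K)=\frac{d}{dt}\big|_{0}\phi(e^{tY}K)$. Derivatives along translations are denoted by $\partial^\beta\phi$.

\begin{definition}
A tame valuation $\phi$ is \emph{regular} if $g\mapsto\phi(gK)$ is smooth on $G$ for each $K\in\cq\cup\ck^+$, and all $Y_1\cdots Y_l\phi$ with $Y_i\in\mathfrak g$ are tame.
\end{definition}

Valuations of the form (\ref{forms}) are regular, and so are the $G$-smooth vectors of $CV(V)$. If $\phi$ is tame and $\rho\in C_c^\infty(G)$, then
$$\phi_\rho(K)=\int_G\rho(g)\phi(gK)\,dg$$
is regular, by Lemma \ref{lem-tame} and dominated convergence. We write $\phi_\eps$ when $\rho$ runs through an approximate identity. Then $\phi_\eps\to\phi$ pointwise.

\subsection{Differentiation with respect to the support function.}\label{diff}

Let $\ct$ be the compact set of possibly degenerate triangles $\conv(0,a,b)$ with $a,b\in B_1$. For $L\in\cq$ put $(M_L\phi)(P)=\phi(P+L)$, and put $\tau_x=M_{\{x\}}$. These operators commute. For regular $\phi$ and $P\in\cq$ define
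$$\|\phi\|_{k,P}=\sup|\partial^\beta\phi(P+L_1+\dots+L_k)|,$$
the supremum being over $|\beta|\leq k$ and over polytopes $L_i\subset B_3$ with at most four vertices. By Lemma \ref{lem-tame}(i) this quantity is bounded when $P$ stays in a ball.

\begin{lemma}\label{lem-triangle}
There is $C=C(n)$ such that for regular $\phi$, $T_i\in\ct$ and $0<t_i\leq1$,
$$|(M_{t_1T_1}-1)\cdots(M_{t_kT_k}-1)\phi(P)|\leq C^kt_1\cdots t_k\|\phi\|_{k,P}.$$
\end{lemma}

{\bf Proof.} It suffices to treat $k=1$ for any valuation on $\cq$ which is smooth under translations, since the general case follows by iteration. Let $T=\conv(0,a,b)$, $I=[0,a]$, $I'=[0,b]$, and let $q=\lfloor1/t\rfloor\geq1/(2t)$. Call an operator $O(c)$ if its value on $\phi$ at $P$ is at most $Cc\|\phi\|_{1,P}$ in absolute value.

Cutting $(s+t)I$ at $sa$ gives $M_{(s+t)I}=M_{sI}+\tau_{sa}(M_{tI}-1)$. With $B(s)=M_{s(I-a)}$ this reads
$$M_{tI}-1=\tau_{ta}B(s+t)-B(s)=B(s+t)-B(s)+O(t)$$
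for $s+t\leq1$. Sum over $s=0,t,\dots,(q-1)t$. The differences telescope, so $q(M_{tI}-1)=O(1)$. Hence $M_{tI}-1=O(t)$.

Next, $(s+t)T$ is the union of the triangles $sT+ta$, $tT+sb$ and the parallelogram $tI+sI'$. Inclusion-exclusion gives
$$M_{(s+t)T}=\tau_{ta}M_{sT}+\tau_{sb}M_{tT}+M_{tI}M_{sI'}-\tau_{ta}M_{sI'}-\tau_{sb}M_{tI}.$$
By fact (a) this holds for degenerate $T$ as well. Multiply by $\tau_{-sb}$ and put $A(s)=M_{s(T-b)}$. We get
$$M_{tT}-M_{tI}=\tau_{tb}A(s+t)-\tau_{ta}A(s)-(M_{tI}-\tau_{ta})M_{s(I'-b)}.$$
The last term is $O(t)$ by the argument for segments; the polygons which occur in it are parallelograms in $B_3$. So $M_{tT}-M_{tI}=A(s+t)-A(s)+O(t)$. The same summation gives $M_{tT}-M_{tI}=O(t)$. \qed

For a function $f$ on $S$ let $\|f\|_\ct$ be the infimum of the total variations of measures $m$ on $\ct$ such that $f=\int h_T\,dm(T)$. This norm is rotation invariant.

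Given $u_0\in S$, choose orthonormal coordinates in which $u_0=(0,\dots,0,1)$. We identify a function $f$ supported in the open upper hemisphere with the function $y\mapsto f(y,1)$ on $\RR^{n-1}$. Put $r=n+2$.

\begin{lemma}\label{lem-ridge}
(i) $\|f\|_\ct\leq C\|f\|_{C^r}$ for all $f\in C^\infty(S)$.

(ii) If $\chi(y)$ is smooth and supported in $|y|\leq1$, and $\xi\in\RR^{n-1}$, then $\|\chi e^{i\lambda\xi\cdot y}\|_\ct=O(\lambda^2)$ as $\lambda\to\infty$.
\end{lemma}

{\bf Proof.} Let $f(y)=\int\hat f(\eta)e^{i\eta\cdot y}d\eta$ be smooth and supported in $|y|\leq1$. We claim that
\begin{equation}\label{barron}
\|f\|_\ct\leq C\Big(\sup|f|+\sum_{|\beta|\leq3}\int(1+|\eta|^2)|\partial^\beta\hat f(\eta)|\,d\eta\Big).
\end{equation}
This gives (ii) at once, and (i) after a partition of unity.

Polar coordinates give the plane wave decomposition
$$f(y)=\int_{S^{n-2}}F_\theta(\theta\cdot y)\,d\theta,\qquad F_\theta(s)=\int_0^\infty\tau^{n-2}\hat f(\tau\theta)e^{i\tau s}d\tau.$$
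The function $-F_\theta''$ is the Fourier transform of $b_\theta(\tau)=\tau_+^n\hat f(\tau\theta)$. Since $n\geq2$, the derivative $b_\theta'''$ is a finite measure, and
$$(1+|a|^3)|F_\theta''(a)|\leq\|b_\theta\|_{L^1}+\|b_\theta'''\|.$$
Treating $\tau\leq1$ and $\tau\geq1$ separately, we see that $\iint(1+|a|)|F_\theta''(a)|\,da\,d\theta$ is bounded by the right hand side of (\ref{barron}).

Since $b_\theta(0)=0$, we have $\int F_\theta''=0$. Also $F_\theta(s)=\int F_\theta''(a)(s-a)_+da$, because both sides have the same second derivative and vanish at $-\infty$. Hence for all $(v,t)\in\RR^{n-1}\times\RR$
$$f(v,t)=\iint F_\theta''(a)\,(\theta\cdot v-at_+)_+\,da\,d\theta;$$
for $t\leq0$ both sides are zero. Finally,
$$(s-at_+)_+=\begin{cases}\max(0,s,s-at),&a\leq0,\\ \max(0,s,at)-\max(0,at),&a\geq0.\end{cases}$$
With $s=\theta\cdot v$, each maximum is $1+|a|$ times the support function of an element of $\ct$. This proves (\ref{barron}). \qed

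\begin{proposition}\label{prop-diff}
Let $\phi$ be regular. Then $\phi$ is smooth on the intersection of $\ck^+$ with any finite dimensional affine subspace of $C^\infty(S,\RR)$. Its derivatives, extended complex multilinearly, satisfy
\begin{equation}\label{derbound}
|d^k\phi(h)(f_1,\dots,f_k)|\leq C_k\prod_{i=1}^k\|f_i\|_\ct\cdot\limsup_{\cq\ni P\to h}\|\phi\|_{k,P}.
\end{equation}
\end{proposition}

{\bf Proof.} Put $\delta_f\phi(h)=\phi(h+f)-\phi(h)$. Let $f_1,\dots,f_k$ be real and smooth, and assume that the box $\Pi=\{h+\sum t_if_i:0\leq t_i\leq1\}$ lies in $\ck^+$. Let $O$ be a bounded neighborhood of $\Pi$ in $\ck$, and put $\Gamma=\sup_{P\in O\cap\cq}\|\phi\|_{k,P}$. We will show that
\begin{equation}\label{findiff}
|\delta_{f_1}\cdots\delta_{f_k}\phi(h)|\leq C^k\,\Gamma\prod\|f_i\|_\ct.
\end{equation}
This suffices, because a continuous function on a domain of $\RR^d$ whose difference quotients of all orders are locally bounded is smooth.

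If $Z=\sum_jt_jT_j$ is a finite Minkowski sum with partial sums $Z_j$, then $M_Z-1=\sum_jM_{Z_{j-1}}(M_{t_jT_j}-1)$. Let $m_i$ be positive measures on $\ct$ of small mass such that the functions $z_i=\int h_T\,dm_i$ are smooth. Let $h'\in\ck^+$ be close to $\Pi$. Approximate $h'$ by polytopes and the $m_i$ by finitely supported measures of the same mass. Lemma \ref{lem-triangle} and the continuity of $\phi$ at the elements of $\ck^+$ give
\begin{equation}\label{positive}
|\delta_{z_1}\cdots\delta_{z_k}\phi(h')|\leq C^k\,\Gamma\prod m_i(\ct).
\end{equation}

Suppose now that $f_i=z_i-w_i$, where $z_i$ and $w_i$ are smooth and come from positive measures whose masses add up to $c_i$. For every $q$, the left hand side of (\ref{findiff}) is the absolute value of a sum of $q^k$ terms
$$\delta_{f_1/q}\cdots\delta_{f_k/q}\phi(h')=\prod_i(\delta_{z_i/q}-\delta_{w_i/q})\,\phi\Big(h'-\frac1q\sum_i w_i\Big),\qquad h'\in\Pi.$$
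For large $q$ the last argument lies in $\ck^+$ and is close to $\Pi$. So (\ref{positive}) bounds each term by $C^k\Gamma\prod(c_i/q)$, and the sum by $C^k\Gamma\prod c_i$.

In general write $f_i=\int h_T\,dm_i$ with a real measure $m_i$. Convolve $f_i$ and the positive and negative parts of $m_i$ with a smooth approximate identity on $SO(n)$. The resulting functions are of the kind just treated, with $c_i$ the total variation of $m_i$, and they tend to $f_i$ in $C^\infty(S)$. Passing to the limit gives (\ref{findiff}). \qed

By Lemma \ref{lem-ridge}(i), Taylor's formula for $\phi$ holds with remainders controlled by the $C^r$-norm. In particular the chain rule applies to smooth families of support functions.

\subsection{The first variation.}\label{variation}

In this subsection $\phi$ is regular and $h\in\ck^+$.

\begin{lemma}\label{lem-smooth}
For $k\geq0$ and $f_i\in C^\infty(S)$ there is $E_h^k(f_1,\dots,f_k)\in C^\infty(S)$ such that for all $f\in C^\infty(S)$
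$$d^{k+1}\phi(h)(f_1,\dots,f_k,f)=\int_Sf\cdot E^k_h(f_1,\dots,f_k)\,du.$$
For each $j$ there is $j'$ with $\|E^k_h(f_1,\dots,f_k)\|_{C^j}\leq C\prod\|f_i\|_{C^{j'}}$, uniformly for $h$ in bounded subsets of $C^\infty(S)$.
\end{lemma}

{\bf Proof.} By (\ref{derbound}), $E_h^k(f_1,\dots,f_k)$ exists as a distribution of order at most $r$. The point is that $r$ depends neither on $k$ nor on $\phi$.

Each $Y\in\mathfrak{so}(n)$ acts on functions on $S$ as a vector field, and the chain rule gives $(Y\phi)(h)=d\phi(h)(Yh)$. Differentiating this identity in $h$ we obtain
\begin{multline*}
d^{k+1}\phi(h)(f_1,\dots,f_k,Yf)=d^{k+1}(Y\phi)(h)(f_1,\dots,f_k,f)\\
-d^{k+2}\phi(h)(Yh,f_1,\dots,f_k,f)-\sum_id^{k+1}\phi(h)(f_1,\dots,Yf_i,\dots,f_k,f).
\end{multline*}
So the derivative of our distribution along $Y$ is a finite sum of distributions of the same kind. By induction all its iterated derivatives along such fields have order at most $r$, with bounds of the required form. These fields span the tangent spaces of $S$, so the Sobolev embedding theorem finishes the proof. \qed

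Write $E_h=E_h^0$. By Taylor's formula and the bounds just proved, $E_h(u)$ depends smoothly on $(h,u)$ when $h$ runs through a smooth family. Its derivatives in $h$ are the functions $E_h^k$.

\begin{lemma}\label{lem-order}
The map $f\mapsto E_h^1(f)$ is a differential operator of order at most two.
\end{lemma}

{\bf Proof.} Let $f_1,f_2\geq0$ have disjoint supports. Lemma \ref{lem-tame}(iv), applied to $h+sf_1$ and $h+tf_2$ with small $s,t\geq0$, gives $d^2\phi(h)(f_1,f_2)=0$. Taking differences removes the sign condition. Thus $E_h^1$ does not increase supports. By Peetre's theorem \cite{P} it is a differential operator with smooth coefficients, of some order $k$. It is symmetric for the bilinear pairing $\int f_1f_2\,du$, so $k$ is even.

Assume that $k\geq4$. Choose $u_0$ and $\xi$ at which the principal symbol does not vanish. Put $F_\lambda=\lambda^{-2}\chi(y)e^{i\lambda\xi\cdot y}$, where $\chi\neq0$ is real with sufficiently small support around $u_0$. Then
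\begin{equation}\label{symbol}
d^2\phi(h)(F_\lambda,\bar F_\lambda)=\lambda^{k-4}(c+o(1)),\qquad c\neq0.
\end{equation}
Let $f_\lambda$ be the real or the imaginary part of $F_\lambda$. These functions are bounded in $C^2$, so $h\pm tf_\lambda\in\ck^+$ for $0\leq t\leq t_0$ and all $\lambda\geq1$. By Lemma \ref{lem-ridge}(ii) they are also bounded in the norm $\|\cdot\|_\ct$. So (\ref{derbound}) gives, uniformly in $\lambda$,
$$\phi(h+tf_\lambda)+\phi(h-tf_\lambda)-2\phi(h)=t^2d^2\phi(h)(f_\lambda,f_\lambda)+O(t^3).$$
Since $f_\lambda\to0$ uniformly and $\phi$ is continuous at $h$, the left hand side tends to $0$ as $\lambda\to\infty$. As $t$ is arbitrarily small, $d^2\phi(h)(f_\lambda,f_\lambda)\to0$. Adding the two parts contradicts (\ref{symbol}). \qed

Let $\ce$ be the vector bundle over $V\times S$ whose fiber at $(x,u)$ consists of the linear combinations of the minors of $A\in Sym(u^\perp)$, the constant $1$ included. We write its sections as functions $e(u,x,A)$. The group $G$ acts on $\ce$ in the natural way.

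\begin{proposition}\label{prop-MA}
There is a unique smooth section $e_\phi$ of $\ce$ such that $E_h(u)=e_\phi(u,J_uh)$ for all $h\in\ck^+$ and $u\in S$.
\end{proposition}

{\bf Proof.} If $h,h'\in\ck^+$ have the same 2-jet at $u$, then by Lemma \ref{lem-order}
$$E_{h'}(u)-E_h(u)=\int_0^1E^1_{h+t(h'-h)}(h'-h)(u)\,dt=0.$$
So $E_h(u)=e(u,J_uh)$ for some function $e$. Every pair $(x,A)$ with $A>0$ is the jet at $u$ of the ellipsoid
$$v\mapsto\langle x-u,v\rangle+\sqrt{\langle u,v\rangle^2+\langle Av',v'\rangle},$$
where $v'$ is the projection of $v$ to $u^\perp$. Hence $e$ is uniquely defined and smooth on the set $A>0$.

Let $e^{(k)}$ be the $k$-th derivative of $e$ in $(x,A)$. Then
\begin{equation}\label{higher}
d^{k+1}\phi(h)(f_1,\dots,f_k,f)=\int_Sf(u)\,e^{(k)}(u,J_uh)(J_uf_1,\dots,J_uf_k)\,du.
\end{equation}
Apply this with $k=2$ to the three functions $\chi(y)e^{i\lambda c_j\xi\cdot y}$, where $\chi\geq0$ is supported near $u_0$ and $(c_1,c_2,c_3)$ is a permutation of $(1,1,-2)$. The result is
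$$\lambda^4c_1^2c_2^2\int\chi^3w\;\partial_A^2e(u,J_uh)(\xi_u^2,\xi_u^2)\,du+O(\lambda^3).$$
Here $w$ is a positive function, $\xi_u\in u^\perp$ depends continuously on $u$ with $\xi_{u_0}=\xi$, and $\xi_u^2=\xi_u\otimes\xi_u$. The form $d^3\phi(h)$ is symmetric, while $c_1^2c_2^2$ takes both values $1$ and $4$. So the integral vanishes. Shrinking the support of $\chi$ we get
$$\partial_A^2e\,(\xi^2,\xi^2)=0\qquad\text{for all }u,\ x,\ A>0,\ \xi\in u^\perp.$$

Let $Q$ be the $k$-th derivative of $e$ in $A$ at some point, and consider the polynomial $Q(\xi_1^2,\dots,\xi_k^2)$. We have $Q(\xi^2,\xi^2,\dots)=0$, and by polarization $Q(\xi^2,\xi\eta,\dots)=0$. So this polynomial does not change when a multiple of one $\xi_i$ is added to another, i.e.\ it is $SL_k$-invariant. By the first fundamental theorem of invariant theory it is a quadratic form in the Pl\"ucker coordinates of $\xi_1\wedge\dots\wedge\xi_k$. In particular it vanishes for $k\geq n$.

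By the Cauchy--Binet formula, the product of two Pl\"ucker coordinates is the value on $(\xi_1^2,\dots,\xi_k^2)$ of the $k$-th derivative of a $k\times k$ minor. Since the $\xi^2$ span $Sym(u^\perp)$, the form $Q$ is the $k$-th derivative of a combination of $k\times k$ minors. Thus $e$ is a polynomial in $A$, and its Taylor expansion consists of minors. \qed

The pull-back of an $(n-1)$-form on $V\times S$ under $u\mapsto(\nabla h(u),u)$ equals $e(u,J_uh)\,du$ for a section $e$ of $\ce$ independent of $h$. This defines a surjective map of vector bundles from the $(n-1)$-forms to $\ce$. Fix a smooth right inverse $e\mapsto\Psi(e)$ of this bundle map. With $q_t(x,u)=(tx,u)$ put
$$\omega(e)=\langle x,u\rangle\int_0^1q_t^*\Psi(e)\,dt.$$

\begin{theorem}\label{thm-regular}
If $\phi$ is regular, then for all $K\in\cq\cup\ck^+$
\begin{equation}\label{formula}
\phi(K)=\phi(\{0\})+\int_{N(K)}\omega(e_\phi).
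\end{equation}
\end{theorem}

{\bf Proof.} For $h\in\ck^+$ and $t>0$ we have
$$\frac{d}{dt}\phi(th)=\int_ShE_{th}\,du=\int_{N(h)}\langle x,u\rangle\,q_t^*\Psi(e_\phi).$$
Integrate over $0<t\leq1$ and use the continuity of $\phi$ at $\{0\}$. This proves (\ref{formula}) on $\ck^+$. Both sides are tame, so Lemma \ref{lem-tame}(iii) applies. \qed

The constant in (\ref{formula}) can be absorbed in the form, since it is the integral over $N(K)$ of a multiple of the volume form of $S$. Thus the regular valuations are exactly those given by smooth forms. In particular they extend continuously to $\ck$.

\subsection{An a priori estimate and its consequences.}\label{apriori}

\begin{proposition}\label{prop-apriori}
(i) For regular $\phi$, $x\in V$, and a smooth section $\zeta$ of $\ce^*$ over $\{x\}\times S$,
$$\Big|\int_S\langle\zeta,e_\phi\rangle\,du\Big|\leq C\|\zeta\|_{C^r}\|\phi\|_{n,\{x\}}.$$

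(ii) For all $j$ and $R$ there are $l,R',C$ such that for regular $\phi$
$$\|e_\phi\|_{C^j(B_R\times S)}\leq C\sup|Y_1\cdots Y_i\phi(P)|.$$
The supremum is over $i\leq l$, over $Y_1,\dots,Y_i$ from a fixed basis of $\mathfrak g$, and over polytopes $P\subset B_{R'}$ with at most $4^n$ vertices.
\end{proposition}

{\bf Proof.} Combine (\ref{derbound}) and (\ref{higher}) for $h=\langle x,\cdot\rangle+\eps$, and let $\eps\to0$. By Theorem \ref{thm-regular} the valuations $\partial^\beta\phi$ are uniformly continuous on bounded subsets of $\ck$. Hence for $k\leq n-1$
$$\Big|\int_Sf\,e_\phi^{(k)}(u,x,0)(J_uf_1,\dots,J_uf_k)\,du\Big|\leq C\|f\|_{C^r}\prod\|f_i\|_{C^r}\,\|\phi\|_{n,\{x\}}.$$
Let the $f_i$ run through a fixed finite set of functions whose 2-jets span at every point of $S$. Any smooth field of jets is a combination of their jets with smooth coefficients, and these coefficients can be absorbed in $f$. So the estimate holds for all Taylor coefficients of $e_\phi$ in $A$ at $A=0$. This is (i).

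The map $\phi\mapsto e_\phi$ commutes with $G$, so $e_{Y\phi}$ is the Lie derivative of $e_\phi$ along $Y$. By (i), the iterated Lie derivatives of $e_\phi$ are bounded in one fixed Sobolev space of negative order over $B_{R+1}\times S$, by suprema of the kind appearing in (ii). Since $G$ is transitive on $V\times S$, the Sobolev embedding theorem gives (ii). \qed

The polytopes in (ii) may be almost degenerate. The next lemma removes this difficulty.

\begin{lemma}\label{lem-fat}
Given $q$ and $R$, there are a constant $C$ and a compact set $\Sigma$ of non-degenerate $n$-simplices with the following property. For every valuation $\phi$ on $\cq$ and every polytope $P\subset B_R$ with at most $q$ vertices, $|\phi(P)|\leq C\sup_\Sigma|\phi|$.
\end{lemma}

{\bf Proof.} In this proof ``bounded'' means bounded in terms of $n,q,R$. We show by induction on $k=\dim P$, for all $q$ and $R$, that $1_P=\sum c_j1_{\sigma_j}$. Here $\sum|c_j|$ is bounded, and the $\sigma_j\subset\aff P$ are simplices of various dimensions taken from a fixed compact family of non-degenerate simplices. The case $k=0$ is trivial.

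Let $k>0$. Since $P$ has a bounded number of facets, comparison of volumes gives a point $y\in B_{R+1}\cap\aff P$ whose distance from $\aff F$ is bounded below for all facets $F$. Almost everywhere in $\aff P$ we have $1_P=\sum_F\pm1_{\conv(F,y)}$. Decompose each $1_F$ by the induction hypothesis and take cones with apex $y$. This gives a combination of the required kind which equals $1_P$ almost everywhere in $\aff P$.

The error is a bounded function with bounded support. It is constant on the relatively open cells of an arrangement of boundedly many hyperplanes in $\aff P$, and it vanishes on the cells of dimension $k$. So it is a bounded combination of indicators of polytopes of smaller dimension with boundedly many vertices. The induction hypothesis applies to these.

It remains to raise dimensions. Let $\sigma$ be a simplex of dimension less than $n$ with a vertex $v$, and let $w$ be a unit vector orthogonal to $\aff\sigma$. Put $\sigma_\pm=\conv(\sigma,v\pm w)$. Then $\sigma_+\cup\sigma_-$ is a simplex and $1_\sigma=1_{\sigma_+}+1_{\sigma_-}-1_{\sigma_+\cup\sigma_-}$. Repeat this until the dimension is $n$. \qed

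\begin{theorem}\label{thm-simplex}
Let $\phi$ be tame and let $\Delta$ be an $n$-simplex. If $g\mapsto\phi(g\Delta)$ is smooth on the affine group, then $\phi$ is given by a smooth form.
\end{theorem}

{\bf Proof.} The functions $g\mapsto\phi_\eps(g\Delta)$ are mollifications of the smooth function $g\mapsto\phi(g\Delta)$, so they converge to it in the $C^\infty$-topology. Therefore each $Y_1\cdots Y_i\phi_\eps$ converges uniformly on compact sets of non-degenerate $n$-simplices. Apply Lemma \ref{lem-fat} and Proposition \ref{prop-apriori}(ii) to $\phi_\eps-\phi_{\eps'}$. We see that $e_{\phi_\eps}$ converges in the $C^\infty$-topology. Now pass to the limit in (\ref{formula}). \qed

{\bf Proof of Theorem \ref{thm-linear} and Corollary \ref{cor-dense}.} A valuation given by a smooth form lies in $SV(V)$ \cite[Proposition 5.1.8]{A1}, so (i) implies (ii) and (iii). The converse implications follow from Theorems \ref{thm-simplex} and \ref{thm-regular} by continuity. The first assertion of the corollary follows.

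If $\phi\in CV(V)$, then $\phi_\eps\to\phi$ in $CV(V)$, and each $\phi_\eps$ is given by a smooth form. On $B_R\times S$ such a form is a uniform limit of smooth forms whose coefficients are polynomials in $x$. These define polynomial valuations. By fact (c) they approximate $\phi_\eps$ uniformly on the bodies contained in $B_R$. \qed

Finally we define $e_\phi$ for every tame $\phi$. For a distributional section $e$ of $\ce$ and $\rho\in C_c^\infty(G)$ put $e*\rho=\int\rho(g)\,g^*e\,dg$. Since $G$ is transitive on $V\times S$, this section is smooth, and it depends continuously on $e$ in the $C^\infty$-topology. For regular $\phi$ we have $e_\phi*\rho=e_{\phi_\rho}$.

\begin{proposition}\label{prop-distr}
Let $\phi$ be tame. Let regular valuations $\phi_j$ converge to $\phi$ pointwise on $\ck^+$, and let them be uniformly bounded on the polytopes in any ball. Then $e_{\phi_j}$ converges to a distributional section $e_\phi$ depending only on $\phi$. If $e_\phi$ is smooth, then (\ref{formula}) holds.
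\end{proposition}

{\bf Proof.} Let $\chi\in C^\infty_c(V)$ be supported in a fixed ball. Apply Proposition \ref{prop-apriori}(i) at $x=0$ to $\int\chi(z)\tau_z\phi_j\,dz$. The derivatives along translations fall on $\chi$, and we get
$$|\langle e_{\phi_j},\chi\otimes\zeta\rangle|\leq C\|\chi\|_{C^n}\|\zeta\|_{C^r}$$
uniformly in $j$. By the kernel theorem the sequence $e_{\phi_j}$ is bounded, hence relatively compact, in the space of distributions.

Let $e$ be the limit of a subsequence. Along it $e_{(\phi_j)_\rho}\to e*\rho$ smoothly, while $(\phi_j)_\rho\to\phi_\rho$ on $\ck^+$ by dominated convergence. For regular $\psi$ the section $e_\psi$ is characterized by
$$\psi(h+f)-\psi(h)=\int_0^1\!\!\int_Sf(u)\,e_\psi(u,J_u(h+tf))\,du\,dt,\qquad h,\,h+f\in\ck^+.$$
Passing to the limit in this identity gives $e*\rho=e_{\phi_\rho}$ for all $\rho$. This determines $e$, so the whole sequence converges.

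If $e$ is smooth, then $e_{\phi_\eps}\to e$ smoothly. So we may pass to the limit in (\ref{formula}) for $\phi_\eps$. \qed

\section{Valuations on manifolds.}\label{manifolds}

Subsection \ref{charts} proves Theorem \ref{thm-manifold}, and Subsection \ref{sheaf} proves Theorem \ref{thm-sheaf}. Theorem \ref{thm-current} and its corollary are proved in Subsection \ref{currents}.

\subsection{Characterization of smooth valuations.}\label{charts}

\begin{definition}
A finitely additive measure $\mu$ on $\cp(X)$ is \emph{convexly continuous} if for every chart $\kappa$ the measure $\kappa_*\mu$ is continuous in the Hausdorff metric on the non-empty convex members of $\cp(\RR^n)$.
\end{definition}

This is the first condition in Theorem \ref{thm-manifold}(iii). By fact (c) every continuous valuation is convexly continuous.

\begin{lemma}\label{lem-chart}
If $\mu$ is convexly continuous on $V$, there is a unique tame valuation which agrees with $\mu$ on $\ck^+$ and on simple polytopes.
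\end{lemma}

{\bf Proof.} Uniqueness follows from Lemma \ref{lem-tame}(iii). Any two linear triangulations have a common subdivision. So the values of $\mu$ on simplices define a linear functional $\phi$ on the span of the indicators of polytopes, and $\phi=\mu$ on simple polytopes. Put $\phi=\mu$ on $\ck^+$. To see that $\phi$ is tame, it is enough to approximate each polytope $P$ by simple polytopes on which $\mu$ tends to $\phi(P)$.

Write $1_P=\sum c_i1_{\sigma_i}$ with simplices $\sigma_i$. Take a simple $n$-polytope $Q$ whose normal fan refines the fans of $P$ and of all $\sigma_i$. It is obtained from $P+\sum\sigma_i+[0,1]^n$ by a small generic parallel displacement of the facets. Then $P+\eps Q$ and all $\sigma_i+\eps Q$ are simple, and
$$\mu(P+\eps Q)=\sum c_i\,\mu(\sigma_i+\eps Q)\to\sum c_i\,\mu(\sigma_i)=\phi(P).$$
\qed

The next lemma strengthens \cite[Lemma 2.4.7]{A2}, and its proof is different.

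\begin{lemma}\label{lem-unique}
Let $\mu$ be convexly continuous on an open set $U\subset V$. If $\mu$ vanishes on all elements of $\ck^+$ contained in $U$, then $\mu=0$.
\end{lemma}

{\bf Proof.} Let $\kappa$ be any chart of $U$, and let $\phi$ be the tame valuation defined by $\kappa_*\mu$. Fix $R>1$. Suppose that $K\in\ck^+$ lies in $B_{R+2}$ and that all its radii of curvature are less than a sufficiently small $r_0$. Then the boundary of $\kappa^{-1}(K)$ has positive curvature. So $\kappa^{-1}(K)\in\ck^+$ and $\phi(K)=0$.

Hence for small $\eps$ the valuation $\phi_\eps$ vanishes on the $C^2$-open set of such bodies lying in the interior of $B_{R+1}$. It follows that for each $(x,u)\in B_R\times S$ the polynomial $e_{\phi_\eps}(u,x,\cdot)$ vanishes on a non-empty open set, and therefore identically. By (\ref{formula}), $\phi_\eps$ is constant on the bodies in $B_R$. The constant is zero, as one sees on a small ball. Letting $\eps\to0$ and then $R\to\infty$, we get $\phi=0$.

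Every smoothly embedded simplex in $U$ is a linear simplex in some chart. Indeed, the embedding extends to a neighborhood of the standard simplex in $\RR^n$, and one can choose this neighborhood diffeomorphic to $\RR^n$ by a map which is the identity near the simplex. So $\mu$ vanishes on all embedded simplices, and by triangulation on $\cp(U)$. \qed

{\bf Proof of Theorem \ref{thm-manifold}.} Clearly (i) implies (ii). Next, (ii) implies (iii), because in a chart a small motion of the vertices of a simplex is induced by a smooth family of compactly supported diffeomorphisms.

Assume (iii), and let $\kappa$ be one of the given charts. By Lemma \ref{lem-chart} and Theorem \ref{thm-simplex}, $\kappa_*\mu$ agrees on $\ck^+$ with a smooth valuation. By Lemma \ref{lem-unique}, applied to the difference, the two agree on all of $\cp(\RR^n)$. So $\mu$ is smooth near every point. \qed

\subsection{The sheaf of continuous valuations.}\label{sheaf}

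{\bf Proof of Theorem \ref{thm-sheaf}.} Finitely additive measures form a sheaf, so we have to show that a locally continuous measure $\mu$ is continuous. A convergent sequence of sets lies in a compact set. By induction on the size of a finite cover we may therefore assume that $X=U_1\cup U_2$, with $\mu$ continuous on $U_1$ and on $U_2$.

Let $P_j\to P_0$ inside a compact set $Z$. It is enough to prove that $\mu(P_j)\to\mu(P_0)$ along a subsequence. We fix a Riemannian metric, identify $\PP_+(T^*X)$ with the unit cosphere bundle, and pass to subsequences freely.

\emph{Step 1: choice of a hypersurface.} Take a smooth function $F_0$ with $F_0>2$ on $Z\setminus U_1$ and $F_0<-2$ on $Z\setminus U_2$. Take an embedding $\iota\colon X\to\RR^d$ and put $F_b=F_0+\langle b,\iota\rangle$. Here $b$ ranges over a ball so small that $|F_b-F_0|<1$ on $Z$. For a unit covector $\xi$ at $x$, let $\vartheta_b(x,\xi)$ be the distance from $dF_b(x)$ to the line $\RR\xi$.

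Put $\gamma=n-\frac32$. The affine map $b\mapsto dF_b(x)$ is onto $T_x^*X$, and $\gamma<n-1$. Hence $\int\vartheta_b^{-\gamma}db\leq C$ uniformly over $Z$. The volumes of $N(P_j)$ are bounded, so Fatou's lemma gives $b$ and a subsequence for which $\int_{N(P_j)}\vartheta_b^{-\gamma}$ is bounded. Write $F=F_b$ and $\vartheta=\vartheta_b$.

We may assume that the images in $X$ of the volume measures of $N(P_j)$ converge weakly to a measure $m$. Fix triangulations of all $P_j$, $j\geq0$. Almost every $s\in(-1,1)$ satisfies $m(\{F=s\})=0$ and is a regular value of $F$ on $X$ and on all open simplices of these triangulations. By the coarea formula and Fatou's lemma we can choose such an $s$ and a subsequence with
\begin{equation}\label{slicebound}
\sup_j\int_{\Sigma_j}\vartheta^{-\gamma}\,d\mathcal H^{n-2}<\infty,\qquad\Sigma_j=N(P_j)\cap\{F=s\}.
\end{equation}

Let $P_j^-$, $P_j^+$, $P_j^=$ be the parts of $P_j$ where $F\leq s$, $F\geq s$, $F=s$. By transversality they belong to $\cp(X)$. They are unions of cells of the subdivision obtained by cutting the triangulation along $\{F=s\}$. Hence
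\begin{equation}\label{cut}
\mu(P_j)=\mu(P_j^-)+\mu(P_j^+)-\mu(P_j^=),
\end{equation}
and the same identity holds for the characteristic cycles. The sets $P_j^-$ and $P_j^=$ lie in a fixed compact subset of $U_1$, and the sets $P_j^+$ in a fixed compact subset of $U_2$. So it suffices to prove that $P_j^-\to P_0^-$. The proof for $P_j^+$ is the same, the case of $P_j^=$ then follows from the identity for cycles, and (\ref{cut}) gives the theorem.

\emph{Step 2: convergence of the pieces.} Let $\Lambda_j$ be the restriction of $CC(P_j)$ to $\{F<s\}$. Since $\{F=s\}$ is null for $m$ and for the volume of $X$, we have $\Lambda_j\to\Lambda_0$ with locally bounded mass. Consequently $\partial\Lambda_j\to\partial\Lambda_0$. The current $\partial\Lambda_j$ is the slice of $CC(P_j)$ over $\{F=s\}$. Put $\Phi(x,\xi,t)=(x,\xi-t\,dF(x))$. With the appropriate orientation of the product,
$$CC(P_j^-)=\Lambda_j+\Phi_*(\partial\Lambda_j\times[0,\infty)).$$
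Indeed, in local coordinates in which $P_j$ is an orthant and $F$ is a coordinate, this reduces to the description of the characteristic cycle of a half-line.

For fixed $t_0$ the map $\Phi$ is proper on $t\leq t_0$. So $\Phi_*(\partial\Lambda_j\times[0,t_0])$ converges to $\Phi_*(\partial\Lambda_0\times[0,t_0])$. It remains to show that, inside the set of covectors of length at most $R$, the mass of $\Phi_*(\partial\Lambda_j\times[0,\infty))$ is bounded, and that the part with $t\geq t_0$ has uniformly small mass when $t_0$ is large.

The zero section contributes a piece of the conormal bundle of the fixed hypersurface $\{F=s\}$ over $Z$. This piece has bounded mass, and $t$ is bounded on it. The rest is parametrized by
$$((x,\xi),\lambda,t)\mapsto(x,-\lambda\xi-t\,dF(x)),\qquad(x,\xi)\in\Sigma_j,\quad\lambda,t\geq0.$$
For fixed $(x,\xi)$, the region where $|\lambda\xi+t\,dF|\leq R$ has area at most $\pi R^2/\vartheta$. On it $t\leq R/\vartheta$ and $1+\lambda+t\leq C/\vartheta$. The Jacobian of the parametrization is at most $C\vartheta(1+\lambda+t)^{n-2}$. So the mass is at most $C\int_{\Sigma_j}\vartheta^{-(n-2)}$, which is bounded by (\ref{slicebound}).

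The part with $t\geq t_0$ comes only from points with $\vartheta\leq R/t_0$. Its mass is therefore at most $Ct_0^{-1/2}\int_{\Sigma_j}\vartheta^{-\gamma}$. This holds also for $j=0$, where $\vartheta$ is bounded below on $\Sigma_0$ by transversality.

Thus $CC(P_j^-)\to CC(P_0^-)$ with locally bounded mass. Since these cycles are conic, the volumes of $N(P_j^-)$ are bounded. \qed

\subsection{The current of a continuous valuation.}\label{currents}

{\bf Proof of Theorem \ref{thm-current}.} (i) Let $f_a$ be a smooth family of diffeomorphisms with $f_0=id$, and let $\rho(a)\,da$ be a smooth probability measure supported near $0$. Put
$$\mu'(P)=\int\rho(a)\,\mu(f_a(P))\,da.$$
If $P_j\to P$ and $a_j\to a$, then $f_{a_j}(P_j)\to f_a(P)$. So $\mu(f_a(P_j))$ converges uniformly in $a$, and $\mu'\in\cc(X)$. Suppose that $\mu$ is smooth near a compact set and the support of $\rho$ is small enough. Then $\mu'$ is also smooth near this set, as one sees by averaging the forms.

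Take a chart and an open ball $B$ in it. Choose the $f_a$, for small $a\in\mathfrak g$, to be supported in the chart and equal to the motions $e^a$ on $B$. On convex bodies in $B$ the valuation $\mu'$ then agrees with a regular valuation. By Theorem \ref{thm-regular} and Lemma \ref{lem-unique}, $\mu'$ is smooth on $B$.

Let $Z_j$ be compact sets whose interiors exhaust $X$. Cover $Z_j$ by finitely many balls, each relatively compact in a ball $B$ as above, and apply this operation for these balls one after another. We obtain a valuation which is smooth near $Z_j$. It is an average of the valuations $\mu(f(\cdot))$ over diffeomorphisms $f$ in an arbitrarily small neighborhood $O_j$ of the identity. Cutting off its forms gives a smooth valuation $\mu_j$ on $X$ with the same values on subsets of $Z_j$. Let the $O_j$ shrink to the identity. Then $\mu_j\to\mu$ pointwise, by the continuity of $\mu$.

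Fix a chart and a point $x$ in it. If simple polytopes $P_j$ shrink to $x$ and $f_j\to id$, then $f_j(P_j)\to\{x\}$. Hence the $\mu_j$ are uniformly bounded on the simple polytopes in some neighborhood of $x$. By continuity they are uniformly bounded on all polytopes there. Cutting by a grid, as in Lemma \ref{lem-tame}(i), gives the bound in every ball.

(ii) Let $\psi$ be a smooth valuation on $V$. Write $T_\psi=\alpha\wedge\Psi$, where $\alpha=\langle u,dx\rangle$. Apply the Stokes formula to the homotopy $(t,u)\mapsto(\nabla(h+tf)(u),u)$. On it $\alpha=f\,dt$, and we obtain
$$d\psi(h)(f)=\int_{N(h)}f\,\Psi.$$
So $e_\psi$ is the restriction of $\Psi$ to the graphs of symmetric matrices. These graphs are dense among the Lagrangian subspaces of the contact hyperplane.

Since $T_\psi$ is closed, $d\alpha\wedge\Psi=0$ on the contact hyperplane, i.e.\ $\Psi$ is primitive there. On a symplectic vector space, a form of middle degree vanishes on all Lagrangian subspaces if and only if it is a multiple of the symplectic form (see \cite{BB}). By the Lefschetz decomposition, $T_\psi$ and $e_\psi$ therefore correspond to each other under a fixed isomorphism of vector bundles.

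Now Lemma \ref{lem-chart} and Proposition \ref{prop-distr} show that in every chart $T_{\mu_j}$ converges to a limit depending only on $\mu$. Diffeomorphisms preserve bounded convergence, so $\mu\mapsto T_\mu$ commutes with them.

(iii) If $\mu$ is smooth, then so is $T_\mu$, as the constant sequence shows. Conversely let $T_\mu$ be smooth. By Proposition \ref{prop-distr}, in each chart $\mu$ is given on $\ck^+$ by (\ref{formula}). By Lemma \ref{lem-unique} it is given by the same formula on all of $\cp(\RR^n)$. So $\mu$ is smooth. If $T_\mu=0$ and $\mu$ vanishes on points, this formula gives $\mu=0$. \qed

{\bf Proof of Corollary \ref{cor-hadwiger}.} If $\mu$ is invariant, then $T_\mu$ is an invariant distributional section of a homogeneous vector bundle. Such a section is smooth and is determined by its value at one point. The function $x\mapsto\mu(\{x\})$ is constant. Now apply Theorem \ref{thm-current}(iii). \qed

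\begin{remark}
Up to sign conventions, $T_\mu$ and the function $x\mapsto\mu(\{x\})$ are the two currents by which Alesker and Bernig \cite{AB} describe a generalized valuation. So Theorem \ref{thm-current} embeds $\cc(X)$ in the space of generalized valuations. We do not determine the image of this embedding.
\end{remark}

We finish by showing that pointwise approximation in Theorem \ref{thm-current} cannot be replaced by approximation which is uniform on sets with bounded normal cycles, and that currents cannot be replaced by continuous forms.

\begin{example}\label{example}
Let $K_0\subset\RR^2$ be a convex body whose boundary meets every $C^\infty$ curve in a set of length zero. For instance, take a $C^2$ boundary whose curvature is positive and nowhere approximately differentiable. For $P\in\cp(\RR^2)$ let $\ell_P$ be the length measure on the boundary of $P$, counted twice on one dimensional components. Put $\mu(P)=\ell_P(K_0)$.

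The non-negative measure $\ell_P$ is obtained by restricting a fixed smooth 1-form to $N(P)$. So $P_j\to P$ implies that $\ell_{P_j}\to\ell_P$ weakly. Since $\ell_P(\partial K_0)=0$, we get $\mu\in\cc(\RR^2)$.

However, $\mu$ tends to the perimeter of $K_0$ along polygons converging to $K_0$ from inside, and it vanishes on polygons containing $K_0$ in their interior. So $\mu$ has no continuous extension to $\ck$. It is therefore not a uniform limit of smooth valuations on the polygons in a large ball, and it is not given by continuous forms. The example also shows that, with the definition of \cite{A2} taken literally, an element of $\cc(V)$ need not define an element of $CV(V)$. This is why we worked with tame valuations.
\end{example}

\end{document}
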